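\documentclass[12pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{question}{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Db}{\mathrm{D^b}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\bP}{\mathbf P}\newcommand{\bA}{\mathbf A}
\newcommand{\bQ}{\mathbf Q}\newcommand{\bR}{\mathbf R}
\newcommand{\bC}{\mathbf C}\newcommand{\bF}{\mathbf F}
\newcommand{\bZ}{\mathbf Z}\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}\newcommand{\cB}{\mathcal B}
\newcommand{\cY}{\mathcal Y}\newcommand{\Qb}{\overline{\bQ}}
\newcommand{\ep}{\epsilon}

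\begin{document}
\title[Rational points on derived equivalent K3 surfaces]{Rational points on derived equivalent K3 surfaces over finitely generated fields, function fields, and local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct derived equivalent K3 surfaces, one with Zariski dense rational points and one with none, over every infinite finitely generated field of characteristic not $2$ and over every function field with uncountable constant field of characteristic $0$. No Brauer twist is needed. If one surface may be twisted, the existence of a rational point also fails to be invariant over $\bR$ and over every discretely valued field of characteristic not $2$.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a K3 surface over a field $k$, and let $\alpha\in\Br(X)$. A $k$-point of the twisted K3 surface $(X,\alpha)$ is a $k$-point of $X$ at which $\alpha$ vanishes. Hassett and Tschinkel~\cite{ht} posed the following problem, both for trivial and for arbitrary Brauer classes.

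\begin{question}
If $\Db(X,\alpha)$ and $\Db(Y,\beta)$ are equivalent over $k$ and $(X,\alpha)$ has a $k$-point, must $(Y,\beta)$ have one?
\end{question}

Without twists, the answer is yes over finite fields of odd characteristic~\cite{lo}, over $\bR$, and under hypotheses on the reduction over $p$-adic fields and $\bC((\tau))$~\cite{ht,ht2}. With twists, Ascher, Dasaratha, Perry, and Zhou~\cite{adpz} found counterexamples over $\bQ$, $\bQ_2$, and $\bR$. Addington, Antieau, Frei, and Honigs~\cite{aafh} gave untwisted counterexamples among torsors under abelian varieties and among hyperk\"ahler fourfolds. For K3 surfaces the difficulty is that derived equivalence preserves the existence of a zero-cycle of degree one~\cite{ht}.

Our main result removes the twists over two large classes of fields. All fields in this paper have characteristic different from $2$.

\begin{theorem}\label{main}
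Let $k$ be either
\begin{itemize}
\item[(a)] an infinite finitely generated field, or
\item[(b)] the function field of a positive-dimensional variety over an uncountable field of characteristic $0$.
\end{itemize}
Then there are K3 surfaces $X$ and $Y$ over $k$ such that:
\begin{enumerate}
\item $\Db(X)$ and $\Db(Y)$ are equivalent over $k$,
\item $Y(k)$ is empty,
\item $X(k)$ is Zariski dense.
\end{enumerate}
\end{theorem}

Together with~\cite[Theorem 1.2]{lo}, this settles the untwisted question for finitely generated fields: the answer is yes exactly when the field is finite. Case (b) includes $\bR(\tau)$, $\bQ_p(\tau)$, and $\bC(\tau)$. The last field has trivial Brauer group, so no Brauer--Manin obstruction is available there.

In our examples $X$ has degree $12$ and $Y$ is its Mukai dual. Hassett and Tschinkel single out this pair in their discussion of Picard number one~\cite[Section 2.2]{ht}, and we treat that case too.

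\begin{theorem}\label{rankone}
For $k$ as in {\rm(b)}, there are derived equivalent K3 surfaces $X$ and $Y$ over $k$, of geometric Picard number one, with $X(k)\neq\emptyset$ and $Y(k)=\emptyset$.
\end{theorem}

Over $\bR$ some twist is necessary. We show that twisting one surface suffices, over $\bR$ and many other fields.

\begin{theorem}\label{twisted}
Suppose $k$ has a nontrivial absolute value whose completion contains a nonsquare. Then there are a K3 surface $Y$ with $Y(k)=\emptyset$, a twisted K3 surface $(X,\alpha)$ with a $k$-point, and a $k$-linear equivalence $\Db(X,\alpha)\simeq\Db(Y)$. In characteristic $0$, the surface $Y$ can be taken of geometric Picard number one.
\end{theorem}

This applies to every local field other than $\bC$, to number fields, and to function fields and Laurent series fields over any constant field.

For Theorem~\ref{main}(a) we use the observation from~\cite{ht} that a point of $Y$ gives a subscheme of $X$ of length at most $5$; see~\cite{aafh} for a related use of $c_2$. We arrange that $X$ reduces at one place to a union of two sextic del Pezzo surfaces. Reciprocity forces the subscheme to reduce into one of the two, and we show this is impossible. The threefold containing $X$ is fibered in sextic del Pezzo surfaces. We describe it using $\bP^2\times\bP^2$ and $(\bP^1)^3$, as in the general theory of Fukuoka~\cite{fuk}. Case (b) is deduced from (a) by restricting a universal family to a very general rational curve, an idea taken from~\cite{ghms,gs}.

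We do not settle characteristic $2$, the untwisted question over $\Qb(\tau)$ or $\overline{\bF}_p(\tau)$, or the untwisted question in Picard number one over global fields.

\section{Construction of the K3 surfaces}\label{construction}
In this section $k$ is a global field and $L/k$ is a cyclic cubic extension. The conjugates of an element $\xi$ of $L$, or of $L\otimes_kF$ for a field $F$, are written $\xi_0,\xi_1,\xi_2$. The triple $(i,j,l)$ is always a cyclic permutation of $(0,1,2)$.

\subsection{Parameters}
Let $e_r(\cdot)$ denote the elementary symmetric functions. Fix $\theta\in L^\times$, write $e_r=e_r(\theta)$, and assume that
\[
a=e_1e_2/e_3
\]
is not a square in $k$. Then $a\ne0,1,9$, so $\theta\notin k$ and the $\theta_i^2$ are distinct. Put $K_2=k(\sqrt a)$, $K_3=L$, and $K=K_2K_3$. Define
\[
A=e_1z+e_3,\qquad B=z+e_2,\qquad G_t(z)=(t-2)A^2-(t+2)zB^2 .
\]
For $z=\ep^2$, set $v_i=\theta_i+\ep$ and $n=v_0v_1v_2=A+\ep B$, and let a bar denote $\ep\mapsto-\ep$. Then $n\bar n=\Delta(z):=\Nm(\theta^2-z)$, and for $t=\lambda+\lambda^{-1}$ we have
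\begin{equation}\label{factor}
G_t=t\Delta-n^2-\bar n^2=-(n-\lambda\bar n)(n-\lambda^{-1}\bar n).
\end{equation}

\begin{lemma}\label{cubic}
For $t\neq\pm2$ the cubic $G_t$ has no triple root. The map $\ep\mapsto n/\bar n$ has geometric monodromy group $S_3$. The discriminant of $G_t$ is $(t^2-4)Q(t)$ times a nonzero square of $k$, where $Q$ is a monic quadratic.
\end{lemma}

\begin{proof}
The roots of $G_t$ are the squares of the roots of $n-\lambda\bar n$. This is a multiple of $\ep^3-\eta e_1\ep^2+e_2\ep-\eta e_3$, where $\eta=(\lambda-1)/(\lambda+1)$. For $\eta\ne0,\infty$, two opposite roots would force $a=1$, and a triple root would force $a=9$. The fibers over $\eta=0,\infty$ are reduced. So the degree $3$ map $n/\bar n$ is nowhere totally ramified, hence separable and not cyclic. The discriminant is a quartic in $t$ vanishing at $\pm2$. Its leading coefficient is the discriminant of $\Delta$, a square because $L$ is cyclic.
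\end{proof}

Call $t$ \emph{regular} if $t\neq\pm2,\infty$ and $G_t$ is separable. A regular $t\in k$ with $t^2-4\in ak^{\times2}$ has \emph{type $2$} if $G_t$ splits over $k$, and \emph{type $6$} if its splitting field is $L$.

\begin{lemma}\label{parameters}
If $\theta$ lies in a suitable dense Zariski open subset of the affine space $L$, there is a value of type $2$, and there are at least fourteen values of type $6$.
\end{lemma}

\begin{proof}
The plane cubic $C$ given by $e_1(\varphi)e_2(\varphi)=a\,e_3(\varphi)$ is smooth, since $a\neq0,1,9$. For $\varphi\in C$ with $e_3(\varphi)\ne0$, put $\mu=e_2/e_2(\varphi)$ and $\psi=\mu\, e_1(\varphi)^2/e_1^2$. Then
\[
\textstyle\prod_i(z-\mu\varphi_i^2)=z\bigl(z+\mu e_2(\varphi)\bigr)^2-\mu\bigl(e_1(\varphi)z+\mu e_3(\varphi)\bigr)^2=zB^2-\psi A^2 .
\]
If $\psi\in ak^{\times2}$, then $t=2(1+\psi)/(1-\psi)$ satisfies $t^2-4\in ak^{\times2}$, and $G_t$ has roots $\mu\varphi_i^2$.

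Take $(1:-1:0)$ as the origin of $C$. The cyclic permutation of coordinates has no fixed point on $C$, so it is translation by a $k$-point of order $3$. Let $\varphi=(\theta_0^{-1}:\theta_1^{-1}:\theta_2^{-1})$. The group $\Gal(L/k)$ fixes $r\varphi$ if $3\mid r$, and permutes its coordinates cyclically otherwise. In particular $\psi(r\varphi)\in k$.

We have $\psi(\varphi)=ae_2^2/e_1^4$. The divisor of $\psi$ is divisible by $2$, because the conic $e_2=0$ is tangent to $C$ at the three coordinate points. By Weil reciprocity, $\psi$ induces a homomorphism $\Pic^0(C_L)\to L^\times/L^{\times2}$. Since $[L:k]$ is odd, it follows that $\psi(r\varphi)\in ak^{\times2}$ for odd $r$.

Use $r=3$ for type $2$, and $r=1,7,\dots,79$ for type $6$. We need each $r\varphi$ to have nonzero coordinates with distinct squares, and the values $\psi(r\varphi)$ to be distinct. These conditions hold for general $\theta$, because multiplication by $r$ is dominant and the functions $\psi\circ[r]$ have different degrees.
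\end{proof}

From now on $\theta$ is as in the lemma. We fix $t_2$ of type $2$ and a root $b$ of $G_{t_2}$. Note that $b\in ak^{\times 2}$.

\subsection{A fourfold}
Put $\rho=\theta^2+e_2$, so that $\rho_i=(\theta_i+\theta_j)(\theta_i+\theta_l)\neq0$, and let $L_0=\{\sigma\in L:\Tr(\sigma/\rho)=0\}$. Let $t=T/U$ be a coordinate on $\bP^1$. Consider the $\bP^7$-bundle over $\bP^1$ with fiber coordinates $x,y\in L$ and $\sigma\in L_0$, whose tautological class $h$ has sections $x,y,T\sigma,U\sigma$. Let $f$ be the fiber class. The two coordinates of $\sigma$ are then sections of $f'=h-f$.

Let $W$ be the closure of the fourfold parametrized by $[\sigma]\in\bP(L_0)$ and $\xi\in L$ through
\begin{equation}\label{param}
U=1,\quad t=\Nm\xi-\Tr\xi,\quad x_i=\sigma_i\xi_i,\quad y_i=\frac{\sigma_j\sigma_l}{\sigma_i}(\xi_j\xi_l-1).
\end{equation}
Substitution shows that on $W$
\begin{equation}\label{eqs}
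\begin{aligned}
y_jy_l&=x_i^2+Tx_i\sigma_i+U^2\sigma_i^2,\\
Uy_i\sigma_i&=x_jx_l-U^2\sigma_j\sigma_l,\\
x_iy_i&=U(T\sigma_j\sigma_l+x_j\sigma_l+x_l\sigma_j).
\end{aligned}
\end{equation}
We record four properties of $W$.

\smallskip\noindent(W1) Fix $\sigma$ with $\Nm\sigma\ne0$. In the coordinates $(T:U:x:y)$ on $\bP^7$, the map~\eqref{param} is the Segre embedding of $(\bP^1)^3$ followed by a linear automorphism. The fiber of $W$ over $[\sigma]$ is this threefold with $\{T=U=0\}$ removed.

\smallskip\noindent(W2) For $t=\lambda+\lambda^{-1}\neq\pm2,\infty$, the equations~\eqref{eqs} span the $2\times2$ minors of
\[
M=\begin{pmatrix}y_0&x_2+\lambda\sigma_2&\lambda x_1+\sigma_1\\
x_2+\lambda^{-1}\sigma_2&y_1&x_0+\lambda\sigma_0\\
\lambda^{-1}x_1+\sigma_1&x_0+\lambda^{-1}\sigma_0&y_2\end{pmatrix},
\]
so they define $\bP^2\times\bP^2$. On it, $\Tr(\sigma/\rho)$ is a bilinear form of determinant $\Nm(\rho)^{-1}(\lambda-\lambda^{-1})^{-2}\ne0$. The resulting smooth divisors form an integral fourfold, so they are the fibers $W_t$. Replacing $\lambda$ by $\lambda^{-1}$ transposes $M$.

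\smallskip\noindent(W3) Where $y_j=1$ and $x_i\neq0$, the equations express the remaining coordinates through $x_i,\sigma,t$. So these are coordinates on this open subset of $W$. As a set, $W\cap\{\sigma=0\}$ is the product of $\bP^1$ with the three conics $x_i^2=y_jy_l$, $x_j=x_l=y_i=0$.

\smallskip\noindent(W4) Suppose $L\otimes F$ is a field, and consider an $F$-point of $W$. If $\sigma=0$ or $U=0$, then~\eqref{eqs} gives $x=0$ and then $y=0$. In particular $\sigma\neq0$, so a point with $t\ne\infty$ has the form~\eqref{param}. Suppose further that $F$ is complete for a discrete valuation and $L\otimes F$ is unramified. If $t\neq\infty$ and $\ord t<0$, then $\ord t=3\ord\xi$ is divisible by $3$.

\subsection{Hexagons}
Consider the following polynomial in $z$, written for $U=1$:
\begin{multline*}
R(z)=\sum_i\Bigl[(\theta_i^2-z)y_i+2(\theta_j\theta_l+z)x_i\\
-\Bigl(2(z+\theta_i^2+e_1\theta_i+e_2)+\frac{G_t(z)-G_t(\theta_i^2)}{\rho_i(z-\theta_i^2)}\Bigr)\sigma_i\Bigr].
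\end{multline*}
Its coefficients are sections of $h$ defined over $k$. The coefficient of $z^2$ is $(t+2)\Tr(\sigma/\rho)$, so on $W$ we may write $R(z)=R_0+zR_1$.

\begin{lemma}\label{diagonal}
Let $F/k$ be a field, $t\in F$ a regular value, and $z_1,z_2,z_3$ the roots of $G_t$. Over a separable closure there are coordinates $p,q$ on $\bP^2\times\bP^2$ with $R(z_r)=p_rq_r$. The Galois group acts on the six divisors $\{p_r=0\}$, $\{q_r=0\}$ through its action on the $z_r$, and exchanges $p$ with $q$ exactly when it exchanges $\lambda$ with $\lambda^{-1}$.

If $F$ contains $L$ and the $z_r$ but not $\lambda$, then at any $F$-point of $W_t$ the ratios of the nonzero $R(z_r)$ are norms from $F(\lambda)$.
\end{lemma}

\begin{proof}
A root $z$ has a unique square root $\ep$ with $n/\bar n=\lambda$, namely $\ep=\eta A/B$. Inverting $\lambda$ changes its sign. With $u=(\bar v_0,\,v_1,\,v_1v_2/\bar v_1)$ we find
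\[
\sum_{r,r'}u_r\bar u_{r'}M_{rr'}=\sum_i\Bigl[v_i\bar v_iy_i+(v_jv_l+\bar v_j\bar v_l)x_i+\Bigl(\frac n{\bar v_i}+\frac{\bar n}{v_i}\Bigr)\sigma_i\Bigr].
\]
This equals $R(z)$, because $G_t(\theta_i^2)=-4\theta_i^2\rho_i^2$ and
\[
\frac n{\bar v_i}+\frac{\bar n}{v_i}=\frac{2(\theta_iA+zB)}{\theta_i^2-z}=-2(z+\theta_i^2+e_1\theta_i+e_2)-\frac{4\theta_i^2\rho_i}{z-\theta_i^2}.
\]
So the three bilinear forms $R(z_r)$ have rank one. By Lagrange interpolation their span contains the rank three form $\Tr(\sigma/\rho)$. Hence their factors are coordinate systems.

The assertion about exchanging $p$ and $q$ follows from (W2) over $FL$. It then holds over $F$, as $[FL:F]$ is odd. In the last statement, $M$ is Hermitian of rank one, so $M_{rr'}=cw_r\bar w_{r'}$ with $c\in F$. Thus each $R(z_r)$ is $c$ times a norm.
\end{proof}

For regular $t$, the curve $H_t=W_t\cap\{R_0=R_1=0\}$ is therefore the hexagon of lines $p_1q_1=p_2q_2=p_3q_3=0$. Its sides correspond to a choice of one root $z_r$ and one of $\lambda^{\pm1}$. Its vertices are the points $(p,q)$ where $p$ and $q$ are coordinate points with different indices. If $t$ has type $6$, then $\Gal(K/k)$ acts simply transitively on the sides and on the vertices.

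Let $S\subset W$ be the threefold $R(b)=0$. Its regular fibers are given by
\begin{equation}\label{fiber}
p_rq_r=(z_r-b)R_1\qquad(r=1,2,3).
\end{equation}
For $t\neq t_2$ this is a smooth sextic del Pezzo surface with anticanonical class $h$. For $t=t_2$ and $z_1=b$ it has two components, conjugate over $K_2$, which meet in a smooth conic $\Gamma=\{p_1=q_1=0\}$.

Parametrize a conic of (W3) by $(y_j,y_l,x_i)=(g^2,g'^2,gg')$. On it
\[
R(z)=(\theta_jg+\theta_lg')^2-z(g-g')^2.
\]
So $R(b)$ has two simple zeros there, and $x_iR_1\neq0$ at both. Hence $S\cap\{\sigma=0\}=\bP^1\times\Pi$, where $\Pi$ is a closed point with residue field $K$. Along this locus $R_1\neq0$, and $\sigma,t$ are \'etale coordinates on $S$. In particular $[\sigma]$ maps each side of $H_t$ isomorphically to $\bP(L_0)$.

\subsection{A pencil of K3 surfaces}

\begin{lemma}\label{components}
There are a linear form $s$ on $L_0$ and a value $t_6$ of type $6$ such that $V_1=S_{t_6}$ and $V_2=S\cap\{s=0\}$ have the following properties.
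\begin{enumerate}
\item $V_2$ is the blowup along $\Pi$ of a smooth sextic del Pezzo surface $\overline V_2$, embedded anticanonically by $h$.
\item On both $V_1$ and $\overline V_2$, the class $h$ is the norm of a divisor over $K_2$, and also of a divisor over $K_3$.
\item $E=V_1\cap V_2$ is a smooth genus one curve, anticanonical on $V_1$ and $V_2$, and $R_1|_E$ has simple zeros.
\item $s$ vanishes at a vertex of $H_{t_*}$ for some regular $t_*\in\bar k$ other than $t_2$ and $t_6$, but at no vertex of the generic hexagon.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{cubic} the vertices sweep out a geometrically irreducible curve. The map $[\sigma]$ is nonconstant on it, as it separates the two ends of a side. So all but finitely many $[s]$ vanish at a vertex over some regular $t_*\neq t_2$. The conic $\Gamma$ misses $\Pi$, since otherwise $\sigma$ would vanish at six of its points and hence on all of it. Thus $[\sigma]$ has degree $2$ on $\Gamma$. By Hilbert irreducibility we may also require that $\Gamma\cap\{s=0\}$ be a closed point of degree $2$.

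The kernel of $s$ is spanned by an element of $L^\times$. Let $\overline V_2$ be the hyperplane section $R(b)=0$ of the corresponding threefold in (W1). Any $L$-point of $S_{t_2}$ lies on $\Gamma$. Therefore the hyperplane section $T=t_2U$ of $\overline V_2$ has no $L$-point, and $\overline V_2$ contains no line over $L$. View its trilinear equation over $L$ as a pencil of $2\times2$ matrices. The determinant has no root over $L$, so it has distinct roots. Hence the pencil is diagonalizable and $\overline V_2$ is smooth. The map $V_2\to\overline V_2$ contracts exactly $\bP^1\times\Pi$, along which $V_2$ is smooth. This proves (1), and shows that $f|_{V_2}$ is anticanonical.

The fiber of $V_2\to\bP^1$ over $t_2$ consists of two connected curves meeting in two points, so it is multiplicative. Thus $V_2$ is a rational elliptic surface, and has at most twelve singular fibers. By Lemma~\ref{parameters} we can choose $t_6\neq t_*$ with smooth fiber $E$. The curve $E$ meets each side of $H_{t_6}$ once. It misses the vertices, because they are all conjugate. This proves (3) and (4). For (2), use $H_{t_6}$ on $V_1$, and the hyperplane sections $T=t_2U$ and $U=0$ on $\overline V_2$. The latter is the sum of the divisors $\xi_i=\infty$.
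\end{proof}

Our surfaces are the members of the pencil
\begin{equation}\label{pencil}
X_m=\{R_1=m\,(T-t_6U)\,s\}\subset S .
\end{equation}
For $m\neq\infty$, the fiber of $X_m$ over $t_6$ is $H_{t_6}$.

\begin{proposition}\label{K3}
Let $m$ lie in an extension $F$ of $k$, and outside a certain finite subset of $\bar k$. Then $X_m$ is a K3 surface, $h$ is very ample on it with $h^2=12$, and $f$ and $f'$ define genus one fibrations. Moreover $X_m(F)$ is Zariski dense.
\end{proposition}

\begin{proof}
The threefold $S$ is smooth along the smooth Cartier divisors $V_1$ and $V_2$. By Lemma~\ref{components}(3), near $E$ the pencil has the \'etale local form $w_1w_2=m^{-1}$ or $w_1w_2=m^{-1}w_3$. So its general member is smooth. The surface $X_\infty=V_1\cup V_2$ is connected, with trivial dualizing sheaf, $H^1(\cO)=0$, and $h^2=12$. Hence the general member is a K3 surface of degree $12$. It misses $\{\sigma=0\}$, which gives the claims about $h$, $f$, and $f'$.

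Next consider the fibers of the $X_m$ over $t_*$. They form a pencil on the smooth surface $S_{t_*}$. The member $\{s=0\}$ is smooth at the base points, so the generic member is a regular curve of arithmetic genus one. It degenerates to a hexagon, so it is smooth with nonconstant $j$-invariant. After excluding finitely many $m$, the fiber of $X_m$ over $t_*$ is smooth, and ordinary if the characteristic is positive.

The six points of $H_t\cap\{s=0\}$ lie on the fiber of $X_m$ over $t$. Two of them are distinct for generic $t$ but collide at $t_*$. Their difference is a nonzero point of a formal group without torsion, so it has infinite order. The six points are conjugate over $\bar F(t)$. Hence $\delta=6P-h$ has infinite order for each of these points $P$.

Under $t=n/\bar n+\bar n/n$, one side of $H_t$ is defined over $F(\ep)$, and so is the corresponding point $P$. The points $P+r\delta$, $r\in\bZ$, then give infinitely many curves on $X_m$ dominated by $\bP^1_F$.
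\end{proof}

\section{Derived equivalence of the K3 surfaces}\label{equivalence}

\subsection{The Mukai dual}
\begin{theorem}[{\cite{mukai}, \cite[Theorem 3.16]{lo}}]\label{dual}
Let $X$ be a K3 surface over a field $F$, with an ample line bundle $h$ of degree $12$. The moduli space $\widehat X$ of Gieseker semistable sheaves of rank $2$ with $c_1=h$ and $c_2=5$ is a K3 surface. There is a universal sheaf over $F$, and it induces an equivalence $\Db(X)\simeq\Db(\widehat X)$.
\end{theorem}

The cited results apply because the Mukai vector $(2,h,3)$ is isotropic, and $\chi(\cE)=5$ and $\chi(\cE(h))=29$ are coprime. In a family of polarized surfaces, the duals form a projective family~\cite{langer}.

We will also use the usual specialization principle. If the generic fiber of a proper family over a smooth variety has a rational point, or a zero-cycle of degree $d$, then so does the fiber over any field-valued point.

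\subsection{A criterion for having no points}
Let $k$ be a global field with data as in Section~\ref{construction}. These may also be obtained by base change from a subfield, provided $K$ remains a field.

Fix a nonempty finite set $\Sigma$ of places, containing the archimedean ones, outside which $K$ is unramified and the whole construction spreads out. Thus the description of $H_{t_6}$ and Lemma~\ref{components}(1),(2) remain valid for the reductions. We also require that $\theta,b,t_2,t_6$ be integral outside $\Sigma$, and that $2$, $a$, $t_2^2-4$, $t_6+2$, $t_2-t_6$, $\Delta(b)$, and the discriminant of $G_{t_2}$ be units.

Let $\mathfrak p\notin\Sigma$ be inert in $K$, and let $m\in k$ be as in Proposition~\ref{K3}, with $\ord_{\mathfrak p}m=-1$. Then~\eqref{pencil} defines a model of $X_m$ at $\mathfrak p$. Its special fiber is the reduction of $V_1\cup V_2$, for which we use the same letters.

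\begin{proposition}\label{criterion}
Suppose that no closed point of $X_m$ of degree at most $5$ specializes into $V_1$ at a place above $\mathfrak p$. Then $\widehat X_m(k)=\emptyset$.
\end{proposition}

\begin{proof}
By Lemma~\ref{components}(2), every curve on $V_1$ or $\overline V_2$ over the residue field has $h$-degree divisible by $6$. By specialization, the same holds for curves on $X_m$ over $k$.

A $k$-point of $\widehat X_m$ gives a sheaf $\cE$ over $k$. It has a nonzero section, since $\chi(\cE)=5$ and $H^2(\cE)=0$. So there is an exact sequence
\begin{equation}\label{serre}
0\to\cO(D)\to\cE^{\vee\vee}\to I_Z(h-D)\to0,
\end{equation}
with $D\geq0$ and $Z$ finite. Semistability and $c_2(\cE^{\vee\vee})\leq5$ give
\[
D\cdot h\leq6,\qquad D\cdot h-D^2+\operatorname{length}Z\leq5 .
\]
Suppose $D\neq0$. Then $D\cdot h=6$. Also $D\cdot f=D\cdot H_{t_6}$ is divisible by $6$, so $D$ is orthogonal to $f$ or to $f'$. Hence $D^2\leq0$, a contradiction. So $D=0$, and $Z$ has length at most $5$.

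Let $Z_0$ be the flat limit of $Z$. It misses $V_1$ by hypothesis. It also misses $\bP^1\times\Pi$, whose closed points have degree divisible by $6$. So $Z_0$ is a subscheme of $\overline V_2$. As $h^0(\overline V_2,h)=7$, it lies on a hyperplane section $C$. This curve has degree $6$, so it is integral, and $\omega_C\cong\cO_C$.

The torsion-free sheaf $I_{Z_0,C}(h)$ has rank one and positive Euler characteristic. It therefore has no nonzero map to $\cO_C$, and its $H^1$ vanishes by duality. Thus linear forms surject onto $H^0(Z_0,h)$, and by Nakayama's lemma onto $H^0(Z,h)$. Hence $H^1(X_m,I_Z(h))=0$. By Serre duality~\eqref{serre} splits, contradicting semistability.
\end{proof}

\section{Brauer classes and local invariants}\label{local}
We keep the notation of Section~\ref{equivalence}. Put
\[
g_2=\frac{t-t_2}{t-t_6},\qquad g_3=\frac{t_6-t}{t_6+2},
\]
and let $\beta_d$ be the cyclic algebra $(K_d/k,g_d)$, for $d=2,3$. At an $F$-point $P$ with $t\neq t_2,t_6,\infty$, the class $\beta_d(P)$ vanishes exactly when $g_d(P)$ is a norm from $K_d\otimes F$.

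\subsection{Places of bad reduction}
At these places we compare $X_m$ with the singular surface $X_0=\{R_0=R_1=0\}$.

\begin{lemma}\label{norms}
Let $F/k$ be a field such that $K_d\otimes F$ is a field, and let $P\in X_0(F)$. Then $g_d(P)$ is finite, nonzero, and a norm from $K_d\otimes F$.
\end{lemma}

\begin{proof}
Suppose first that $t(P)=\infty$. Then $g_2(P)=1$. If $d=3$, then $x=y=0$ by (W4), and the equations $R(\theta_i^2)=0$ give $\sigma=0$. So this case does not occur.

Now let $t=t(P)$ be finite. We claim that $G_t$ has a root in $F$, and that one of $t^2-4$ and $Q(t)$ is a square in $F$. For regular $t$, the Galois group fixes a side or a vertex of $H_t$. In the first case it fixes a root and $\lambda$. In the second it fixes a root, and exchanges the other two exactly when it inverts $\lambda$; so $Q(t)$ is a square. For $t=\pm2$ the claim is clear from the definition of $G_t$. For the remaining values, $Q(t)=0$ and $G_t$ has a unique simple root by Lemma~\ref{cubic}. This proves the claim.

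Let $d=3$, and let $z\in F$ be a root of $G_t$. Then $t\neq t_6$. Write $G_{t_6}(z)=(t_6+2)\Nm(\zeta-z)$ with $\zeta\in L$. Since $G_t=G_{t_6}+(t-t_6)\Delta$, we get $g_3(P)=\Nm(\zeta-z)/\Nm(\theta^2-z)$.

Let $d=2$, and let $\widetilde Q$ be one of the two monic quadratics whose value at $t$ is a square. Its values at $t_2$ and $t_6$ lie in $ak^{\times2}$, so $t\ne t_2,t_6$. Choose $\ell=\ell_1t+\ell_0$ over $k$ with $\widetilde Q=a\ell^2$ at $t_2$ and $t_6$. Then
\[
\widetilde Q(t)-a\ell(t)^2=(1-a\ell_1^2)(t-t_2)(t-t_6),
\]
which shows that $g_2(P)$ is a norm.
\end{proof}

\begin{lemma}\label{bad}
Let $\mathfrak v$ be any place of $k$. If $|m|_{\mathfrak v}$ is small enough, then $\beta_2(P)=\beta_3(P)=0$ for every finite extension $F/k_{\mathfrak v}$ and every $P\in X_m(F)$ with $t\neq t_2,t_6,\infty$.
\end{lemma}

\begin{proof}
Otherwise there are $m_r\to0$ and $P_r\in X_{m_r}(F_r)$ with $\beta_d(P_r)\neq0$, for a fixed $d$. Let $F$ be a nonprincipal ultraproduct of the $F_r$. The bounded sequences form a valuation ring $O\subset F$. It contains $k$, and $(m_r)$ lies in its maximal ideal. It is henselian, being a coarsening of a henselian valuation ring or a convex subring of a real closed field.

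The point $P=(P_r)$ reduces to a point of $X_0$ over the residue field of $O$. As $K_d$ splits over no $F_r$, it does not split over this residue field. By Lemma~\ref{norms} and Hensel's lemma, $g_d(P)$ is a norm. Hence so is some $g_d(P_r)$, a contradiction.
\end{proof}

\subsection{The remaining places}

\begin{lemma}\label{good}
Let $\mathfrak v\notin\Sigma$, let $F/k_{\mathfrak v}$ be finite, and suppose $K_d\otimes F$ is a field. Let $P\in X_m(F)$ satisfy $t\neq t_2,t_6,\infty$ and $R_1\neq0$. Then
\[
\ord g_d(P)\equiv\max\{\ord(t-t_6),0\}\pmod d .
\]
If $m$ is integral at $\mathfrak v$, then $\beta_d(P)=0$.
\end{lemma}

\begin{proof}
For $d=3$ the congruence follows from (W4). For $d=2$ we must show that $\ord(t-t_2)$ is even whenever it is positive. We may replace $F$ by $FL$, which is unramified of odd degree. By Hensel's lemma, $G_t$ has three roots in $F$, of which only $z_1$ is congruent to $b$, and $F(\lambda)=F(\sqrt a)$. By~\eqref{fiber} and Lemma~\ref{diagonal}, the ratio $(z_1-b)/(z_2-b)$ is a norm from this unramified extension. So $\ord(z_1-b)$ is even. We conclude using
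\[
(t-t_2)\Delta(b)=G_t(b)=(t+2)(z_1-b)(z_2-b)(z_3-b).
\]

If $m$ is integral and $\ord(t-t_6)>0$, then $P$ reduces to a point of $H_{t_6}$. This would force $K$ to split over $F$. So $d$ divides $\ord g_d(P)$, and $g_d(P)$ is a norm.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Examples over finitely generated fields}\label{fg}

\begin{proposition}\label{global}
In the setting of Section~\ref{local}, there are infinitely many $m\in k$ with $\widehat X_m(k)=\emptyset$.
\end{proposition}

\begin{proof}
Choose places $\mathfrak p,\mathfrak q\notin\Sigma$, with $\mathfrak p$ inert and $\mathfrak q$ totally split in $K$. By strong approximation away from $\mathfrak q$, there are infinitely many $m$ which satisfy Lemma~\ref{bad} at the places of $\Sigma$, have $\ord_{\mathfrak p}m=-1$, and are integral outside $\Sigma\cup\{\mathfrak p,\mathfrak q\}$. Discard those excluded by Proposition~\ref{K3}. We check the hypothesis of Proposition~\ref{criterion}.

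Let $P$ be a closed point of degree at most $5$ which specializes into $V_1$ at some place $w\mid\mathfrak p$ of $k(P)$. At any such place its reduction misses $H_{t_6}$, whose closed points have degree divisible by $6$. So $R_1$ is a unit there, and~\eqref{pencil} gives
\[
0<\ord_w(t-t_6)\leq e(w/\mathfrak p).
\]
In particular $R_1(P)\neq0$ and $t(P)\neq t_2,t_6,\infty$. It also follows that
\[
\nu=\sum_{w\mid\mathfrak p}f(w/\mathfrak p)\max\{\ord_w(t-t_6),0\}
\]
satisfies $1\leq\nu\leq5$. Here $e(w/\mathfrak p)$ and $f(w/\mathfrak p)$ are the ramification index and residue degree.

The class $\beta_d(P)$ vanishes at all places not above $\mathfrak p$, by Lemmas~\ref{bad} and~\ref{good} and the choice of $\mathfrak q$. Normalize $\beta_d$ using the Frobenius at $\mathfrak p$. Its invariant at $w\mid\mathfrak p$ is then $f(w/\mathfrak p)\ord_w(g_d)/d$. By Lemma~\ref{good} these invariants add up to $\nu/d$ in $\bQ/\bZ$. Reciprocity for $k(P)$, with $d=2$ and $d=3$, gives $6\mid\nu$. This is a contradiction.
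\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}{\rm(a)}]
Choose a subfield $k_0\subset k$ isomorphic to $\bQ$ or $\bF_p(\tau)$. A regular closed point on a model of $k/k_0$ gives a valuation ring $O$ of $k$, containing $k_0$, whose residue field $k_1$ is finite over $k_0$. Choose a cyclic cubic extension $L/k_0$ which does not embed in $k_1$. By Hilbert irreducibility there is $\theta\in L$ as in Lemma~\ref{parameters} for which $e_1e_2/e_3$ is not a square in $k_1$. Carry out Section~\ref{construction} over $k_0$.

Proposition~\ref{global}, applied over $k_1$, gives $m_1\in k_1$ as in Proposition~\ref{K3} with $\widehat X_{m_1}(k_1)=\emptyset$. Lift it to $m\in O$, and put $X=X_m$ and $Y=\widehat X$. A $k$-point of $Y$ would specialize to $\widehat X_{m_1}$, so $Y(k)=\emptyset$. The other assertions are Theorem~\ref{dual} and Proposition~\ref{K3}.
\end{proof}

\subsection{Examples over function fields}
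The next proposition transfers examples from many variables to one. Its proof is given in Section~\ref{restrictionproof}. By a \emph{rational curve} we mean a geometrically integral curve of geometric genus zero, possibly without rational points.

\begin{proposition}\label{restriction}
Let $Y$ be a nonisotrivial K3 surface over $\bQ(\bP^N)$, with $N\geq2$. Suppose that over $\Qb(\bP^N)$ it has no rational point and contains no rational curve. Then for every $k$ as in Theorem~\ref{main}{\rm(b)} there is an embedding $\bQ(\bP^N)\to k$ for which $Y(k)=\emptyset$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}{\rm(b)}]
The pair $(L,\theta)$, and with it $W$, varies over an open subset of the rational variety $\bA^3_\bQ/(\bZ/3)$. Let $\cB_0$ parametrize $(L,\theta)$ together with a pencil $\Lambda$ in the ten-dimensional space of sections $x,y,T\sigma,U\sigma$. Let $X$ be the base locus in $W$ of the generic pencil. It specializes to $X_m$, so it is a K3 surface of degree $12$ with genus one fibrations $f$ and $f'$. Put $Y=\widehat X$.

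Let $\cB$ parametrize in addition a point of the base locus of the form~\eqref{param}. It is a Grassmannian bundle over the space of $(\theta,[\sigma],\xi)$, so it is smooth and rational over $\bQ$. Its function field is that of $X$.

The points of $X$ over $\bQ(\cB)$ are thus the rational self-maps of $X$. The maps $P\mapsto P+r(6P-h)$ along $f$ give infinitely many points on one fiber of $f$. Composing with the analogous maps along $f'$ gives infinitely many points on each of infinitely many fibers of $f'$. So these points are Zariski dense. It remains to check the hypotheses of Proposition~\ref{restriction}.

The surface $X$ has the type II degeneration $V_1\cup V_2$, so it is not isotrivial. Neither is $Y$, which has the same transcendental Hodge structure.

A point of $Y$ over $\Qb(\cB)$ would be defined over $k_1(\cB)$ for a number field $k_1$. It would specialize to a $k_1$-point on the example over $k_1$ from Section~\ref{fg}, which has none.

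Rational curves on $Y$ are rigid, and $\Qb(\cB_0)$ is algebraically closed in $\Qb(\cB)$. So a rational curve over the latter field descends to the former. It carries a zero-cycle of degree $2$. Taking $c_2$ of the universal sheaf gives a zero-cycle of degree $10$ on $X$ over $\Qb(\cB_0)$. Keep $\theta$ generic, and specialize $\Lambda$ to the pencil $(T-\tau U)\sigma$, where $\tau$ is an indeterminate. Then $W_\tau\cup\{\sigma=0\}$ has a closed point of degree prime to $3$. Its field has a place above $\tau=\infty$ whose ramification index and residue degree are prime to $3$. This contradicts (W4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rankone}]
Let $\cB_0'$ be the Hilbert scheme of smooth nondegenerate K3 surfaces of degree $12$ in $\bP^7$. It is smooth and geometrically irreducible. Let $\cB'$ be the universal surface. The generic surface $X$ and its dual $Y$ have geometric Picard number one. By specialization to the previous family, $Y$ has no point over $\Qb(\cB')$, and $X$ has no zero-cycle of degree $10$ over $\Qb(\cB_0')$. As before, $Y$ contains no rational curve over $\Qb(\cB')$.

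Mukai~\cite{mukai2} showed that a general K3 surface of degree $12$ is a linear section of the spinor tenfold in $\bP^{15}$, uniquely up to $\mathrm{Spin}_{10}$. Let $\cB''$ parametrize a linear embedding $\bP^7\to\bP^{15}$ together with a point of $\bP^7$ mapping to the tenfold. This variety is rational over $\bQ$ and dominates $\cB'$. A general such surface has no automorphisms, so the general fiber is an orbit of $\mathrm{Spin}_{10}$. In particular it is geometrically unirational.

A point of $Y$ over $\Qb(\cB'')$ is a rational map from the generic fiber to $Y$. Its image would be a rational point or a rational curve over $\Qb(\cB')$. A rational curve over $\Qb(\cB'')$ would descend to $\Qb(\cB')$ by rigidity. So neither exists, and Proposition~\ref{restriction} applies over $\bQ(\cB'')$, where $X$ has its tautological point.
\end{proof}

\subsection{Examples over valued fields}
We use Mukai's correspondence between K3 surfaces of degrees $8$ and $2$, in the following form (\cite[Sections 3.5 and 5]{kuz}; see~\cite{abb} for arbitrary fields). Suppose a net of quadrics in $\bP^5$ has a smooth surface $Y$ as base locus and a smooth discriminant sextic. Then its even Clifford algebra is the pushforward of an Azumaya algebra on a K3 double cover $X\to\bP^2$. If $\alpha$ is the class of this algebra, then $\Db(Y)\simeq\Db(X,\alpha)$.

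\begin{proof}[Proof of Theorem~\ref{twisted}]
Choose $a\in k$ which is not a square in the completion. All norms on a finite-dimensional space over a complete field are equivalent. So there is $c>0$ with $|x^2-ay^2|\geq c\max\{|x|,|y|\}^2$ for all $x,y\in k$. Put $N_r=x_r^2-ay_r^2$ for $r=1,2,3$, and consider the net spanned by
\[
N_1-N_2+\ep x_3y_3,\qquad N_2+\ep P,\qquad N_3+\ep P'.
\]
Here $P$ and $P'$ are quadratic forms whose $42$ coefficients have the form $1/(u^2-a)$, with independent parameters $u\in k$. These coefficients are bounded by $1/c$. So we can fix $\ep\neq0$ small enough that the base locus $Y$ has no $k$-point, whatever the parameters.

The first form is nondegenerate and the other two are geometrically general. So for general parameters, $Y$ and the discriminant are smooth. The first form is hyperbolic, so its even Clifford algebra is $M_4(k)\times M_4(k)$. This gives a $k$-point of $X$ at which $\alpha$ vanishes.

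In characteristic $0$, the geometric generic member has Picard number one by the Noether--Lefschetz theorem. For a smooth projective family over the finitely generated field $\bQ(a,\ep)$, the rational parameters at which the geometric Picard number jumps form a thin set (\cite{andre}; see~\cite[Section 8]{mp}). We choose parameters outside this set.
\end{proof}

\subsection{Proof of Proposition~\ref{restriction}}\label{restrictionproof}
Put $F=\Qb(\bP^N)$. Let $\Omega\supset\Qb$ be algebraically closed. Let $\gamma:\bP^1_\Omega\to\bP^N$ be \emph{generic}, that is, given by cubic forms with algebraically independent coefficients. It embeds $F$ in $\Omega(\tau)$. The first three steps show that $Y(\Omega(\tau))=\emptyset$.

\smallskip\noindent\emph{Step 1: specialization.} Suppose a proper $F$-scheme has a point over $\gamma$. By the Nullstellensatz it has one over every generic map. It then has a point over any map $\gamma'$ of degree at most $3$ which induces an embedding of $F$, the constants being algebraically closed. Indeed, take $\gamma'+\ep\gamma''$, where $\ep$ and the coefficients of $\gamma''$ are new indeterminates, and specialize $\ep$ to $0$ using the Gauss valuation.

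By Bertini's theorem, $F$ is algebraically closed in the function field of the geometric generic line. By specialization, it is algebraically closed in $\Omega(\tau)$ as well.

\smallskip\noindent\emph{Step 2: a point lies on a curve defined over $F$.} Let $\pi:\cY\to\bP^N$ be a smooth projective model of $Y$ over $\Qb$. Suppose $\phi:\bP^1_\Omega\to\cY$ lifts $\gamma$. The double dual of $\pi_*\omega_{\cY/\bP^N}$ is a line bundle. It has positive degree, by positivity of the Hodge bundle of a nonisotrivial family over a general line~\cite{fujita}. Hence $\omega_{\cY/\bP^N}\otimes\pi^*\cO(-1)$ has a nonzero section over the complement of a codimension two subset of $\bP^N$. The curve $\gamma$ misses this subset.

Suppose $\phi$ lies in no proper subvariety of $\cY$ defined over $\Qb$. Then $\deg\phi^*\omega_{\cY/\bP^N}\geq3$. By generic smoothness $\phi$ is free~\cite[II.3.10]{kollar}. So at $\phi$ the scheme $\Hom(\bP^1,\cY)$ has dimension
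\[
-\deg\phi^*\omega_\cY+N+2\leq4N+2 .
\]
But $\phi$ maps to the generic point of the space of cubic maps to $\bP^N$, which has dimension $4N+3$. This is impossible.

Thus $\phi$ does not map to the generic point of $Y_F$. Nor does it map to a closed point, since that would be an $F$-point by Step~1. So it maps to the generic point of a curve, which is geometrically integral by Step~1. Its normalization $C$ has positive genus and no $F$-point, but it has a point over $\gamma$.

\smallskip\noindent\emph{Step 3: no such curve exists.} We degenerate to a pair of lines, as in~\cite{gs}. Take $u,v,w\in\Omega^N$ with algebraically independent coordinates. By Step~1, $C$ has a point over the conic $u+v\tau+w\tau'$, where $\tau\tau'=\ep$, with constants in $\overline{\Omega((\ep))}$. As $\ep\to0$, it gives sections $\phi_1,\phi_2$ over the lines $u+v\tau$ and $u+w\tau'$. Resolve the total space and the section over the node. This joins $\phi_1(u)$ to $\phi_2(u)$ by a chain of rational curves mapping to $C_u$. Hence $\phi_1(u)=\phi_2(u)$.

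Suppose $C$ is not constant over the geometric generic line. Then its sections there are rigid. Indeed, a moving family would make $C$ the image of a constant curve, and so a constant curve in its constant Jacobian. Each $\phi_r$ is therefore algebraic over the field of definition of its line. The common value at $u$ is algebraic over both $\bQ(u,v)$ and $\bQ(u,w)$, hence over $\bQ(u)$. Since $u$ is a generic point of the first line, $\phi_1$ is algebraic over $F$. By Step~1 it is an $F$-point, a contradiction.

Suppose instead that $C$ is constant over the generic line, so that it is isotrivial. If its genus is at least $2$, the finite extension of $F$ trivializing it splits over the line. By Step~1, $C$ is constant. In genus $1$, the same argument shows that the Jacobian $J$ is constant. The class of $C$ then comes from a homomorphism $\Gal(\bar F/F)\to J[r]$ for some $r$. This homomorphism vanishes over the line, because $J(\Omega(\tau))=J(\Omega)$ is divisible. So it vanishes by Step~1. In both cases $C(F)\neq\emptyset$, a contradiction.

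\smallskip\noindent\emph{Step 4: arbitrary function fields.} Write $k=\kappa(Z)$, with $\kappa$ uncountable and $Z$ geometrically integral. Choose a finitely generated subfield $\kappa_0\subset\kappa$ over which $Z$ and a nonconstant rational function $g$ are defined. Choose $\gamma$ with coefficients in $\kappa$ algebraically independent over $\kappa_0$, and embed $\bQ(\bP^N)$ in $k$ by $\gamma(g)$.

Suppose $Y(k)\neq\emptyset$. Let $\Omega'\supset\kappa_0$ be algebraically closed, and let $\gamma'$ have coefficients in $\Omega'$ algebraically independent over $\kappa_0$. By the Nullstellensatz, $Y$ has an $\Omega'(Z)$-point over $\gamma'(g)$.

Choose a smooth point $z\in Z(\bar\kappa_0)$ with local coordinates $g_1=g-g(z),g_2,\dots,g_n$. Take $\Omega'=\overline{\bar\kappa((\ep))}$ and $\gamma'(g)=\gamma(g_1/\ep)$. Expanding at $z$ and substituting $g_r=\ep\tau_r$ embeds $\Omega'(Z)$ in the field of Puiseux series in $\ep$ over $\bar\kappa(\tau_1,\dots,\tau_n)$. By properness we may specialize $\ep$, and then $\tau_2,\dots,\tau_n$. This gives a $\bar\kappa(\tau_1)$-point of $Y$ over $\gamma(\tau_1)$, contrary to Steps~2 and~3. \qed

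\end{document}
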